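\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hess}{Hess}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\title[Uniform bounds for harmonic maps]{Uniform bounds for harmonic maps of large energy: the optimal exponent in Taubes' compactness theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For harmonic maps into negatively curved manifolds of bounded geometry, in any dimension, we prove that the pull-back metric divided by the energy remains bounded in the Lipschitz norm as the energy diverges. For flat $\mathrm{PSL}(2,\mathbb C)$ connections $A+ia$ with $d_A^*a=0$, it follows that $|a|/\|a\|_{L^2}$ is uniformly bounded in $C^{0,1/2}$ and that $|F_A|\le C\|a\|_{L^2}^{4/3}$. Both exponents are optimal. The compactness theory of Taubes and of Walpuski and Zhang provides only an unspecified H\"older exponent. The proof adapts the approximate Liouville argument of Soave and Zilio for strongly competing systems, with a quantitative approximation by tree-valued maps in place of the Alt--Caffarelli--Friedman formula.
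\end{abstract}

\maketitle

\section{Introduction and main results}

This paper determines the best uniform regularity of diverging families of solutions to
\begin{equation}\label{flat}
F_A=a\wedge a,\qquad d_Aa=0,\qquad d_A^*a=0
\end{equation}
on a closed Riemannian manifold $M$ of dimension $m\ge2$. Here $A$ is a connection on a principal $\mathrm{SO}(3)$-bundle and $a$ is a $1$-form with values in the adjoint bundle. The first two equations say that $A+ia$ is a flat $\mathrm{PSL}(2,\mathbb C)$ connection. The norm $\|a\|_{L^2}$ obeys no a priori bound, and we look for estimates with the right dependence on it. We also treat harmonic maps into negatively curved manifolds, where the large parameter is the energy. In these two model cases we prove the following.

\begin{theorem}\label{thm: gauge}
There are $C,c>0$, depending only on $M$, such that every solution of \eqref{flat} with $L:=\|a\|_{L^2(M)}\ge1$ satisfies
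\[
|a|\,|\nabla_Aa|\le CL^2,\qquad \big\||a|\big\|_{C^{0,1/2}(M)}\le CL,\qquad |F_A|\le CL^{4/3}e^{-c|a|^3/L^2}.
\]
\end{theorem}

\begin{theorem}\label{thm: closed}
Let $(M',h)$ be a closed manifold of negative sectional curvature. There is $C=C(M,M')$ such that every harmonic map $u:M\to M'$, in any homotopy class, satisfies
\[
\|u^*h\|_{\Lip(M)}\le C\int_M|du|^2 .
\]
\end{theorem}

\subsection{Introduction to the problem}

The two statements are linked by the correspondence of Donaldson \cite{Do} and Corlette \cite{Co}. On a simply connected open set, a solution of \eqref{flat} determines a harmonic map $u$ into hyperbolic space $\mathbb H^3$. The connection $A$ is the pull-back of the Levi-Civita connection, and
\begin{equation}\label{dictionary}
|a|,\ |\nabla_Aa|,\ |F_A|\quad\text{are fixed multiples of}\quad |du|,\ |\nabla du|,\ |\Lambda^2du|,
\end{equation}
where $|\Lambda^2du|^2=\sum_{i<j}|du(e_i)\wedge du(e_j)|^2$ in an orthonormal frame.

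If the target has sectional curvature at most $-1$, the Bochner formula of Eells and Sampson \cite{ES} gives
\begin{equation}\label{bochner}
\tfrac12\Delta|du|^2\ge|\nabla du|^2+2|\Lambda^2du|^2+\mathrm{Ric}(du,du).
\end{equation}
Let $\En$ be the energy of $u$. When \eqref{bochner} is written for $du/\sqrt\En$, the quartic term carries the factor $\En$. It acts like the coupling in a strongly competing system: as $\En\to+\infty$, the singular values of $du$ compete, and at most one survives at each point. The limits are harmonic maps into $\R$-trees \cite{DDW}, whose differentials are two-valued, or $\mathbb Z/2$, harmonic $1$-forms; see \cite{GS,Sun,HWZ}.

Inequality \eqref{bochner} bounds $|du|^2$ by $C\En$. Standard elliptic theory then applies on balls of radius $\En^{-1/2}$, and for $\En\ge1$ it gives $|\nabla(u^*h)|\le C\En^{3/2}$. This yields no modulus of continuity for $u^*h/\En$.

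\subsection{Known bounds in H\"older spaces}

On surfaces the trace-free part of $u^*h$ is given by a holomorphic quadratic differential, and the degeneration is well understood. We refer to Wolf \cite{Wo}, Minsky \cite{Mi}, Mazzeo, Swoboda, Weiss and Witt \cite{MSWW}, and Mochizuki \cite{Mo}. Beyond dimension two there is no such holomorphic object in general. Taubes overcame this difficulty by means of a frequency function. We recall the part of the result which concerns regularity, in the form given by Walpuski and Zhang.

\begin{theorem*}[Taubes \cite{Ta1}, Walpuski and Zhang \cite{WZ}]
Let $M$ be oriented and three-dimensional, and let $(A_n,a_n)$ solve \eqref{flat} with $L_n=\|a_n\|_{L^2}\to+\infty$. There are $\alpha\in(0,1)$ and a $\mathbb Z/2$ harmonic $1$-form $\nu$ such that, along a subsequence, $|a_n|/L_n\to|\nu|$ in $C^{0,\alpha}(M)$.
\end{theorem*}

Related compactness theorems hold in dimension four \cite{Ta2} and for the Seiberg--Witten equations with several spinors \cite{HW}. Parker \cite{Pa} improved the convergence to $C^\infty_\loc$ away from the zero set of $\nu$.

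These works leave open how regular the sequence is across the zero set, since the exponent $\alpha$ is not explicit. The model $\nu=\mathrm{Re}(z^{1/2}dz)$ shows that it cannot exceed $1/2$. The model solutions of \cite{MSWW} also suggest that the curvature cannot concentrate below the length $L^{-2/3}$, a scale which appears in \cite{Pa} as well. To our knowledge, for $m\ge3$ neither the exponent nor the scale had been established for general solutions. Theorem \ref{thm: gauge} gives both, with no assumption on the zero set.

\subsection{Main results}

From now on $(X,h)$ is a complete, simply connected manifold with sectional curvature at most $-1$, whose curvature tensor is bounded together with each of its covariant derivatives. The domain $(\Omega,g)$ is any smooth Riemannian manifold of dimension $m\ge2$ without boundary, possibly incomplete. We set $\En(u):=\int_\Omega|du|^2$.

\begin{theorem}\label{thm: main}
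For every compact $K\subset\Omega$ there is $C=C(\Omega,g,K,X)$ such that every harmonic map $u:\Omega\to X$ satisfies
\[
\sup_K|du|\,|\nabla du|\le C\,\En(u).
\]
In particular $|\nabla(u^*h)|\le 2C\,\En(u)$ on $K$.
\end{theorem}

\begin{theorem}\label{thm: curvature}
For every compact $K\subset\Omega$ there are $C,c>0$, with the same dependence, such that every harmonic map $u:\Omega\to X$ with $1\le\En=\En(u)<+\infty$ satisfies on $K$
\[
|\nabla du|\le C\En^{2/3},\qquad |\Lambda^2du|\le C\En^{2/3}e^{-c|du|^3/\En}.
\]
\end{theorem}

\begin{corollary}\label{cor: compact}
Let $u_n:\Omega\to X$ be harmonic maps of finite energy with $\En(u_n)\to+\infty$. Along a subsequence, $u_n^*h/\En(u_n)$ converges in $C^{0,\alpha}_\loc$, for every $\alpha<1$, to a locally Lipschitz tensor $q$. Near each point where $q\ne0$, one has $q=df\otimes df$ for a harmonic function $f$.
\end{corollary}

To deduce Theorems \ref{thm: gauge} and \ref{thm: closed}, cover $M$ by compact subsets of finitely many simply connected charts. In the first case use \eqref{dictionary} and the inequality $|s-t|^2\le|s^2-t^2|$ for $s,t\ge0$. In the second, multiply $h$ by a constant and lift $u$ to the universal cover of $M'$.

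\medskip
\paragraph{\textbf{Remarks}}
1) The results are optimal in every dimension. The Lipschitz bound cannot be improved to a modulus of continuity for the first derivatives, and the exponents $1/2$ and $4/3$ in Theorem \ref{thm: gauge} are sharp. See Section \ref{sec: curvature}.\\
2) Up to scaling, every rank one symmetric space of noncompact type is an admissible target. Thus the estimates apply to harmonic metrics on flat bundles with structure group $\mathrm{SO}(k,1)$, $\mathrm{SU}(k,1)$ or $\mathrm{Sp}(k,1)$.\\
3) The proof uses the map $u$, and not only its differential. It therefore does not cover the connections with merely bounded complex curvature which are also allowed in \cite{Ta1}, nor the general solutions of the equations in \cite{Ta2,HW}.

\subsection{Outline of the proof (exact vs.\ approximate Liouville theorems)}

The strategy comes from the work of Soave and Zilio \cite{SZ} on the system $-\Delta u_i=-\beta u_i\sum_{j\ne i}u_j^2$. Below the optimal exponent, uniform bounds follow from a blow-up and a Liouville theorem, as in \cite{NTTV}. At the optimal exponent the Liouville theorem is false. Their idea is to keep working with the blow-up sequence, and to transport its nondegeneracy from the unit scale back to the original one. The scales are divided at the radius where Almgren's frequency crosses the critical value. Above that radius Almgren's formula is enough. Below it they use an Alt--Caffarelli--Friedman formula with summable errors.

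We meet the same obstruction. A blow-up at a maximum of $|du||\nabla du|$ produces maps which grow at most like $|x|^{3/2}$, and nontrivial entire harmonic maps with this growth exist. So we divide the scales at the radius where the frequency reaches $3/2$.

Below this radius we need a substitute for the Alt--Caffarelli--Friedman formula. We show that a harmonic map with large image is close, at a polynomial rate, to a minimizing map into a finite tree. For such maps no order of vanishing lies between $1$ and $3/2$, and this yields a monotonicity formula of order $3/2$ with summable errors. Transferring regularity from a limit problem through a rate of approximation is a familiar device in quantitative homogenization \cite{AS}. Here, since we work at the critical exponent, we cannot afford to lose a fixed factor at each step.

\subsection{Plan of the paper}
The blow-up sequence is studied in Section \ref{sec: blow-up}. Section \ref{sec: monotonicity} contains the monotonicity formulae and the approximation by trees. Theorem \ref{thm: main} is proved in Section \ref{sec: lipschitz}, and the remaining statements in Section \ref{sec: curvature}.

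\medskip
\paragraph{\textbf{Notation}}
$B_r(x)$ is a Euclidean ball of $\R^m$, and $B_r=B_r(0)$. We call a metric $g$ on $\overline{B_R}$ \emph{$\kappa$-flat on $B_R$} if
\[
g_{ij}(x)x^j=x^i\qquad\text{and}\qquad R^k|D^kg|\le\kappa\quad\text{for }k=1,2,3.
\]
The coordinates are then normal at $0$, and $g$ is $(\kappa r/R)$-flat on $B_r$ for $r\le R$. We always assume $\kappa\le\kappa_0$, where $\kappa_0<1/2$ is a small dimensional constant. To \emph{rescale $B_r$ to $B_1$} means to replace $u$ and $g_{ij}$ with $u(r\,\cdot)$ and $g_{ij}(r\,\cdot)$. This multiplies $|du|$ by $r$, and $|\nabla du|$ and $|\Lambda^2du|$ by $r^2$. Positive constants $C,c$ may change at each occurrence, but never depend on $u$ or on $n$.

\section{Asymptotics of the blow-up sequence}\label{sec: blow-up}

If $g$ is $\kappa_0$-flat on $B_{2r}$ and $u$ is harmonic, then \eqref{bochner} and the mean value inequality give
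\begin{equation}\label{gradient}
\sup_{B_r}|du|^2\le \frac{C(m)}{r^{m}}\int_{B_{2r}}|du|^2 .
\end{equation}

Suppose that Theorem \ref{thm: main} fails. Then there are harmonic maps $u_n$ and points $y_n\in K$ with
\begin{equation}\label{absurd}
|du_n|\,|\nabla du_n|(y_n)>n\,\En(u_n).
\end{equation}
Fix $\rho_0>0$ so small that the closed $3\rho_0$-neighbourhood of $K$ is compact, and that $g$ is $\kappa_0$-flat on $B_{2\rho_0}$ in normal coordinates at any point within distance $\rho_0$ of $K$. Let $x_n$ maximize
\[
\big(\rho_0-\dist(x,y_n)\big)\,|du_n|\,|\nabla du_n|(x)
\]
on the closed ball of radius $\rho_0$ about $y_n$. Put
\[
L_n:=|du_n|\,|\nabla du_n|(x_n),\qquad \rho_n:=\tfrac12\big(\rho_0-\dist(x_n,y_n)\big),
\]
\[
r_n:=\frac{|du_n|^2(x_n)}{L_n},\qquad R_n:=\frac{\rho_n}{r_n},\qquad \lambda_n:=r_n|du_n|(x_n).
\]
The blow-up sequence and its normalized energy density are
\[
v_n(x):=u_n\big(\exp_{x_n}(r_nx)\big),\qquad e_n:=\lambda_n^{-2}|dv_n|^2 .
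\]
Each $v_n$ is harmonic for the rescaled metric $g_n$, which is $\kappa_0$-flat on $B_{R_n}$. The number $\lambda_n^2$ plays the role of the competition parameter.

\begin{lemma}\label{lem: basic}
The following properties hold.
\begin{enumerate}
\item $R_n\to+\infty$ and $R_n^{-1}\sup_{B_{R_n}}e_n\to0$.
\item $|dv_n|(0)=|\nabla dv_n|(0)=\lambda_n$, and $|dv_n|\,|\nabla dv_n|\le2\lambda_n^2$ in $B_{R_n}$.
\item Along a subsequence, $e_n$ converges locally uniformly in $\R^m$ to a subharmonic function $e$ with $0\le e\le1+4|x|$.
\item If $e$ is constant, then $\lambda_n^{-1}|\nabla dv_n|\to0$ in $L^2_\loc(\R^m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By maximality and \eqref{absurd}, $2\rho_nL_n\ge\rho_0n\En(u_n)$. By \eqref{gradient}, $|du_n|^2\le C\En(u_n)$ within distance $\rho_n$ of $x_n$. Hence
\[
1=e_n(0)\le\sup_{B_{R_n}}e_n\le\frac{C\En(u_n)}{L_nr_n}=\frac{C\En(u_n)}{L_n\rho_n}R_n\le\frac Cn R_n,
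\]
which proves (1). Maximality also gives $|du_n||\nabla du_n|\le2L_n$ within distance $\rho_n$ of $x_n$, and (2) follows by scaling. In particular $|\nabla e_n|\le4$, so a subsequence converges. The metrics $g_n$ tend to the Euclidean one in $C^3_\loc$. Testing \eqref{bochner} with $0\le\varphi\in C_c^\infty(\R^m)$, we obtain
\[
0\le\limsup_{n\to\infty}\int\varphi\,\lambda_n^{-2}|\nabla dv_n|^2\le\frac12\int e\,\Delta\varphi .
\]
This completes the proof of (3) and proves (4).
\end{proof}

We want to show that $e$ is not constant. For this, the information $|\nabla dv_n|(0)=\lambda_n$ must survive in the limit. The next two lemmas ensure it, for bounded and for diverging $\lambda_n$ respectively.

\begin{lemma}\label{lem: small}
Let $g$ be $\kappa_0$-flat on $B_1$ and let $u$ be harmonic, with $|du|\le\lambda\le\bar\lambda$ in $B_1$. Let $U$ be the expression of $u$ in normal coordinates centred at $u(0)$. Then, with $C=C(m,X,\bar\lambda)$,
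\[
|\Delta_gU|\le C\lambda^2,\qquad \|U\|_{C^{2,1/2}(B_{1/2})}+\big\||\nabla du|\big\|_{C^{0,1/2}(B_{1/2})}\le C\lambda .
\]
\end{lemma}

\begin{proof}
The image of $u$ lies in a ball of radius $\bar\lambda$. On that ball $h$ is uniformly equivalent to the Euclidean metric and its coefficients have bounded derivatives. The equation is
\begin{equation}\label{equation}
\Delta_gU^\alpha=-\Gamma^\alpha_{\beta\gamma}(U)\,g^{ij}\partial_iU^\beta\partial_jU^\gamma ,
\end{equation}
and its right-hand side is at most $C\lambda^2$. Interior $W^{2,p}$ estimates bound $U/\lambda$ in $C^{1,1/2}(B_{3/4})$, and Schauder estimates conclude the proof.
\end{proof}

The second lemma is an exponential decay estimate, of a kind known from \cite{Wo,Mi,Mo,Pa}.

\begin{lemma}\label{lem: decay}
There are $\sigma\in(0,\kappa_0]$ and $\lambda_*,C,c>0$, depending only on $m$ and $X$, with the following property. Let $g$ be $\sigma$-flat on $B_1$ and let $u$ be harmonic, with
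\[
\lambda:=|du|(0)\ge\lambda_*,\qquad |\nabla du|\le\sigma\lambda\quad\text{in }B_1 .
\]
Then there is a function $t$ such that, on $B_{1/8}$,
\[
|\Delta_gt|+|u^*h-dt\otimes dt|+|\Lambda^2du|\le Ce^{-c\lambda},\qquad
\|t\|_{C^{2,1/2}}+\big\||\nabla du|\big\|_{C^{0,1/2}}\le C\lambda .
\]
\end{lemma}

\begin{proof}
We take $\sigma$ small and then $\lambda_*\ge1/\sigma$ large. In Steps 1 and 2, $C$ depends only on $m$.

\smallskip
\textbf{Step 1)} \emph{The image lies near a geodesic.}
We have $\lambda/2\le|du|\le2\lambda$ in $B_1$. Testing \eqref{bochner} with a cut-off function gives $\int_{B_{1/2}}|\Lambda^2du|^2\le C\lambda^2$. The function $|\Lambda^2du|$ has Lipschitz constant at most $C\sigma\lambda^2$, so
\[
|\Lambda^2du|(0)\le C\lambda+C\sigma\lambda^2\le C\sigma\lambda^2 .
\]
Thus all the singular values of $du(0)$ but the largest are at most $C\sigma\lambda$. Moreover $|\nabla(du(\partial_j))|\le C\sigma\lambda$ for every $j$. After a rotation of the coordinates we therefore have
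\begin{equation}\label{rank one}
|du(\partial_1)|\ge\lambda/2,\qquad |du(\partial_j)|\le C\sigma\lambda\quad(j\ge2)\qquad\text{in }B_1 .
\end{equation}
Let $\xi(s):=u(s,0,\dots,0)$ for $|s|\le1/2$. Let $\gamma$ be a complete geodesic through the endpoints of $\xi$, and let $\ell:=\dist(\cdot,\gamma)$. Outside $\gamma$, Hessian comparison gives $\Hess\ell\ge\tanh\ell\,(h-d\ell\otimes d\ell)$, whence
\begin{equation}\label{hessian}
\Hess(\sinh\ell)\ge(\sinh\ell)\,h .
\end{equation}
At a positive maximum of $\ell\circ\xi$ this yields $\tanh\ell\le|\nabla_s\xi'|/|\xi'|^2\le C\sigma/\lambda$. Hence $\ell\circ\xi\le1$, and \eqref{rank one} gives $\ell\circ u\le1+C\sigma\lambda$ in $B_{1/2}$.

\smallskip
\textbf{Step 2)} \emph{The distance from the geodesic is exponentially small.}
By \eqref{hessian}, the function $f:=\sinh(\ell\circ u)$ satisfies $\Delta_gf\ge|du|^2f\ge\lambda^2f/4$ where it is positive. For $y\in B_{1/4}$ let
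\[
\psi(x):=\sum_{j=1}^m\cosh\big(\lambda(x_j-y_j)/4\big).
\]
Then $\Delta_g\psi\le\lambda^2\psi/4$, and $\psi\ge\frac12e^{\lambda/(16\sqrt m)}$ on $\partial B_{1/4}(y)$. By the maximum principle
\[
f(y)\le2m\exp\Big(1+C\sigma\lambda-\frac{\lambda}{16\sqrt m}\Big).
\]
We now fix $\sigma$ and $\lambda_*$ so that $\ell\circ u\le e^{-c\lambda}$ in $B_{1/4}$.

\smallskip
\textbf{Step 3)} \emph{Conclusion.}
Use Fermi coordinates along $\gamma$, defined by a parallel orthonormal frame. On $\gamma$ the metric is Euclidean and the Christoffel symbols vanish. Within distance $1$ of $\gamma$, their derivatives are bounded in terms of $X$ only. Write $u$ as $U=(t,z)$, where $t$ is the coordinate along $\gamma$, normalized by $t(0)=0$.

In $B_{1/4}$ we have $|z|+|\Gamma(U)|\le Ce^{-c\lambda}$, $|DU|\le C\lambda$ and $|D^2U|\le C\lambda^2$. Hence the terms $\Gamma^\alpha_{\beta\gamma}(U)\partial_iU^\beta\partial_jU^\gamma$ are bounded by $C\lambda^2e^{-c\lambda}$, and their gradients by $C\lambda^3$. By interpolation their $C^{0,1/2}$ norms are at most $Ce^{-c\lambda}$, with a smaller $c$. Schauder estimates for \eqref{equation} give, on $B_{1/8}$,
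\[
|\Delta_gt|+\|z\|_{C^{2,1/2}}\le Ce^{-c\lambda},\qquad \|t\|_{C^{2,1/2}}\le C\lambda .
\]
Finally, $h_{\alpha\beta}(U)-\delta_{\alpha\beta}$ is exponentially small in $C^1$. Writing $u^*h$, $\Lambda^2du$ and $\nabla du$ in coordinates, we obtain all the assertions.
\end{proof}

\begin{lemma}\label{lem: lambda}
There is $c>0$ such that $\lambda_n\ge c$ for every $n$.
\end{lemma}

\begin{proof}
Suppose that $\lambda_n\to0$ along a subsequence. Let $V_n$ represent $v_n$ in normal coordinates at $v_n(0)$. We apply Lemma \ref{lem: small} after rescaling an arbitrary fixed ball to $B_1$. A subsequence of $V_n/\lambda_n$ then converges in $C^2_\loc(\R^m)$ to a vector of harmonic functions $V$, with $|DV|^2\le1+4|x|$ and $|D^2V(0)|=1$. This is impossible, because $DV$ is constant by Liouville's theorem.
\end{proof}

\begin{lemma}\label{lem: non constant}
The function $e$ is not constant.
\end{lemma}

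\begin{proof}
The functions $\lambda_n^{-1}|\nabla dv_n|$ equal $1$ at the origin. By Lemma \ref{lem: basic}(4), it suffices to show that a subsequence is equicontinuous in a fixed neighbourhood of $0$.

If $(\lambda_n)$ is bounded, this follows from Lemma \ref{lem: small}. Otherwise we may assume $\lambda_n\to+\infty$. Let $s:=\sigma/4$. In $B_s$ we have $e_n\ge1/2$, and hence $|\nabla dv_n|\le3\lambda_n$. After rescaling $B_s$ to $B_1$, Lemma \ref{lem: decay} applies for large $n$ with $\lambda=s\lambda_n$, and gives the equicontinuity.
\end{proof}

The next statement collects what Section \ref{sec: lipschitz} will need.

\begin{proposition}\label{prop: summary}
If Theorem \ref{thm: main} fails, there are $R_n\to+\infty$, metrics $g_n$ which are $\kappa_0$-flat on $B_{R_n}$, and harmonic maps $v_n:(B_{R_n},g_n)\to X$ such that:
\begin{itemize}
\item $\lambda_n=|dv_n|(0)\ge c>0$;
\item $e_n=\lambda_n^{-2}|dv_n|^2$ converges locally uniformly to a nonconstant subharmonic function $e\ge0$;
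\item $\sup_{B_{R_n}}e_n=o(R_n)$.
\end{itemize}
\end{proposition}

\section{Monotonicity formulae}\label{sec: monotonicity}

\subsection{The Almgren formula for harmonic maps}

Let $g$ be $\kappa_0$-flat on $B_R$ and let $u:B_R\to X$ be harmonic, with $du(0)\ne0$. Write $d:=d_X(u,u(0))$ and, integrating with respect to $g$, set
\[
H(r):=\frac1{r^{m-1}}\int_{\partial B_r}d^2,\qquad E(r):=\frac1{r^{m-2}}\int_{B_r}|du|^2,\qquad N(r):=\frac{E(r)}{H(r)} .
\]
These quantities are invariant under rescaling. The monotonicity of $N$ is due to Gromov and Schoen \cite{GS}. We repeat the computation, since we also need an upper bound on the growth of $H$.

\begin{lemma}\label{lem: almgren}
There is $C_0=C_0(m)$ such that $e^{C_0r/R}N(r)$ is nondecreasing on $(0,R)$, and
\begin{equation}\label{log H}
2N-C_0\frac rR\ \le\ r(\log H)'\ \le\ 2N+r(\log N)'+C_0\frac rR .
\end{equation}
Moreover, with $C=C(m)$,
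\begin{equation}\label{caccioppoli}
H(r)\le CH(r')\quad(r\le r'<R),\qquad r^2\sup_{B_r}|du|^2\le CH(4r)\quad(4r<R).
\end{equation}
\end{lemma}

\begin{proof}
Let $P:=r^{2-m}\int_{\partial B_r}d\,\partial_rd$ and $Q:=r^{3-m}\int_{\partial B_r}|\partial_ru|^2$. Since $\Delta_gd^2\ge2|du|^2$, we have $P\ge E>0$. By the Cauchy--Schwarz inequality $P^2\le HQ$, and in particular $H>0$. We differentiate $H$, and test the divergence-free tensor $\frac12|du|^2g-u^*h$ with the field $r\partial_r$. This gives
\begin{equation}\label{identities}
rH'=2P+O(r/R)H,\qquad rE'=2Q+O(r/R)E .
\end{equation}
Therefore
\[
r(\log N)'+C\frac rR\ge\frac{2P^2}{HE}-\frac{2P}H=\frac{2P}{E}\Big(\frac PH-N\Big)\ge2\Big(\frac PH-N\Big)\ge0 .
\]
The monotonicity and \eqref{log H} follow. From \eqref{identities} we also get $(e^{Cr/R}H)'\ge2E/r$. This proves the first inequality in \eqref{caccioppoli}. Integrating over $(2r,4r)$ gives $E(2r)\le CH(4r)$, and the second inequality follows from \eqref{gradient}.
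\end{proof}

\subsection{The Almgren formula for maps into trees}

A \emph{finite tree} $T$ is a tree with finitely many edges, each of finite length, endowed with the path distance $d_T$. For maps $w:B_1\to T$ the domain always carries the Euclidean metric. We write $H(w,x,r)$, $E(w,x,r)$ and $N(w,x,r)$ for the quantities above centred at $x$, with $d=d_T(w,w(x))$. We use the following results from \cite[Sections 1--3 and 6]{GS}; see also \cite{KS}.

\begin{theorem}[Gromov and Schoen]\label{thm: GS}
Every Lipschitz map $\overline{B_1}\to T$ has the same boundary values as some energy minimizing map. If $w:B_1\to T$ is energy minimizing, then:
\begin{enumerate}
\item $w$ is locally Lipschitz, and $r^2\sup_{B_{r/2}(x)}|\nabla w|^2\le C(m)E(w,x,r)$, with a constant independent of $T$;
\item for every $q\in T$, the function $d_T(w,q)$ is subharmonic and $\Delta d_T^2(w,q)\ge2|\nabla w|^2$.
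\end{enumerate}
If moreover $w$ is not constant, then:
\begin{enumerate}\setcounter{enumi}{2}
\item $N(w,x,r)$ is well defined and nondecreasing in $r$, its limit $\ord(x)$ as $r\to0$ is at least $1$, and $H(w,x,r)/r^{2\ord(x)}$ is nondecreasing;
\item near a point of order $1$, the map $w$ is a harmonic function with nonvanishing gradient, followed by an isometric embedding of an interval into $T$.
\end{enumerate}
\end{theorem}

From (2) and (3) we obtain
\begin{equation}\label{E and H}
H(w,x,r)\le E(w,x,r)\le C(m)H(w,x,2r).
\end{equation}
On an open set of points of order $1$, the differentials of the functions in (4) define, up to sign, a nonvanishing $1$-form $\omega$ with harmonic components and $|\omega|=|\nabla w|$. If the set is simply connected, the sign can be chosen globally.

The following gap is known; see \cite{ST}. We recall the argument.

\begin{lemma}\label{lem: gap}
If $\ord(x)>1$, then $\ord(x)\ge3/2$.
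\end{lemma}

\begin{proof}
A tangent map at $x$ is a nonconstant minimizer, homogeneous of degree $\ord(x)$, with values in a finite union of half-lines with a common origin \cite[Section 3]{GS}. Suppose that such a minimizer $w$ exists on some $\R^k$ with degree $\alpha\in(1,3/2)$, and take $k$ minimal. Clearly $k\ge2$.

By upper semicontinuity and homogeneity, every $y\ne0$ has order at most $\alpha$. If this order exceeded $1$, a tangent map at $y$ would be invariant in the direction $y$ \cite[Section 6]{GS}, against the minimality of $k$. So $\pm\omega$ is defined on $\R^k\setminus\{0\}$, and $|\omega|^2$ is homogeneous of degree $2\alpha-2\in(0,1)$.

If $k\ge3$, then $\omega$ is single-valued and extends harmonically across $0$. If $k=2$, then $(\omega_1-i\omega_2)^2$ extends to an entire holomorphic function of modulus $|\omega|^2$. Both conclusions contradict the value of the degree.
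\end{proof}

\subsection{A perturbed monotonicity formula of order $3/2$}

By Lemma \ref{lem: gap}, $H/r^3$ is monotone for a tree-valued minimizer at every point of order greater than $1$. The next theorem is an approximate version of this fact for maps into $X$. It says that superlinear growth over many scales forces growth of order $3/2$, up to a polynomially small error.

\begin{theorem}\label{thm: perturbed}
Given $\delta\in(0,1/2)$ and $D\ge1$, there are $\eta_0,C_*>0$, depending only on $m,\delta,D$, with the following property. Let $0<\eta\le\eta_0$, let $g$ be $\eta$-flat on $B_1$, and let $u:\overline{B_1}\to X$ be a harmonic map such that
\begin{itemize}
\item[($h1$)] $H(1)^{1/2}\ge1/\eta$, and $|du|\le DH(1)^{1/2}$ in $B_1$;
\item[($h2$)] whenever $\eta\le r\le r'\le1$,
\[
\frac1D\Big(\frac{r'}r\Big)^{2+2\delta}\le\frac{H(r')}{H(r)}\le D\Big(\frac{r'}r\Big)^3 .
\]
\end{itemize}
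Then $H(1/4)\ge8\,(1-C_*\eta^{1/28})\,H(1/8)$.
\end{theorem}

The proof relies on Gromov's approximation of hyperbolic spaces by trees, see \cite[Section 6.1]{Gr} and \cite[Chapter 8]{CDP}.

\begin{lemma}[Gromov]\label{lem: gromov}
Let $Y$ be a union of $k$ geodesic segments issuing from one point of a $\delta_0$-hyperbolic geodesic space. There are a finite tree $T$ and a surjection $\Phi:Y\to T$ such that, with an absolute constant $C$,
\[
d(p,p')-C\delta_0\log(2k)\le d_T(\Phi(p),\Phi(p'))\le d(p,p')\qquad\text{for }p,p'\in Y .
\]
\end{lemma}

We now show that this approximation of the target carries over to harmonic maps.

\begin{lemma}\label{lem: approximation}
Let $\eta>0$ be smaller than a dimensional constant, and let $g$ be $\eta$-flat on $B_1$. Let $u:\overline{B_1}\to X$ be harmonic, with $|du|\le\lambda$ for some $\lambda\ge1/\eta$. Then there are a finite tree $T$ and a minimizing map $w:B_1\to T$ such that $|\nabla w|\le C$ in $B_{1/2}$ and
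\[
\big|\lambda^{-1}d_X(u(x),u(0))-d_T(w(x),w(0))\big|\le C\eta^{1/14}\qquad\text{for }x\in B_1 ,
\]
where $C=C(m)$.
\end{lemma}

\begin{proof}
Put $\tilde d:=d_X/\lambda$ and $\eps:=\eta^{1/2}$. The space $(X,\tilde d)$ is $C\eta$-hyperbolic, and $u$ is $2$-Lipschitz from the Euclidean ball into it.

\smallskip
\textbf{Step 1)} \emph{Construction of $T$ and $w$.}
Let $S\ni0$ be a maximal $\eps$-separated subset of $\overline{B_1}$. It has at most $C\eps^{-m}$ points. Let $Y$ be the union of the segments joining $u(0)$ to the points of $u(S)$. Lemma \ref{lem: gromov} provides $\Phi:Y\to T$ with additive error $C\eta\log(1/\eta)\le\eps$. The diameter of $T$ is at most $4$.

The map $\Phi\circ u$ is $2$-Lipschitz on $S$. Pairwise intersecting closed balls of $T$ have a common point, so this map extends to a $2$-Lipschitz map $\varphi:\overline{B_1}\to T$. Comparing $x$ with a point of $S$ at distance at most $\eps$, we find
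\begin{equation}\label{rough}
\big|\tilde d(u(x),p)-d_T(\varphi(x),\Phi(p))\big|\le5\eps\qquad\text{for }x\in\overline{B_1},\ p\in Y .
\end{equation}

Let $w$ be a minimizer with the boundary values of $\varphi$. Theorem \ref{thm: GS}(1), \eqref{E and H} and the bound on the diameter give
\begin{equation}\label{interior}
|\nabla w|(x)\le\frac{C}{1-|x|}.
\end{equation}
For $\zeta\in\partial B_1$, the subharmonic function $d_T(w,\varphi(\zeta))$ lies below the harmonic extension of $2|\cdot-\zeta|$, and hence below $C|\cdot-\zeta|^{1/2}$. Thus $F:=d_T(w,\varphi)$ is continuous on $\overline{B_1}$, and
\begin{equation}\label{boundary}
F(x)\le C(1-|x|)^{1/2}.
\end{equation}
In view of \eqref{rough} with $p=u(0)$, it remains to prove that $\mu:=\max F$ is at most $C\eps^{1/7}$. We may assume $\mu>0$.

\smallskip
\textbf{Step 2)} \emph{Splitting of the distance.}
Let $x_0$ be a maximum point of $F+\frac\mu2|x|^2$ in $\overline{B_1}$. Then $F(x_0)\ge\mu/2$, so $1-|x_0|\ge c\mu^2$ by \eqref{boundary}. Let $s:=c_1\mu^3$ and $B:=B_s(x_0)$. If $c_1=c_1(m)$ is small, then $\overline B\subset B_1$, and by \eqref{interior} the maps $w$ and $\varphi$ stay on $B$ at distance less than $\mu/4$ from their respective values at $x_0$.

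Let $q$ be the midpoint of $w(x_0)$ and $\varphi(x_0)$. The sets $w(B)$ and $\varphi(B)$ lie in different components of $T\setminus\{q\}$. Therefore
\[
F=d_T(w,q)+d_T(\varphi,q)\qquad\text{in }B .
\]
Choose $p\in Y$ with $\Phi(p)=q$, and set $f:=\tilde d(u,p)$. By \eqref{rough},
\begin{equation}\label{splitting}
|F-d_T(w,q)-f|\le5\eps\qquad\text{in }B .
\end{equation}

\smallskip
\textbf{Step 3)} \emph{Mean value inequalities.}
Denote by $\langle\cdot\rangle$ the Euclidean average over $B$. The function $f$ is $2$-Lipschitz. It is subharmonic for $g$, because $u$ is harmonic and $\tilde d(\cdot,p)$ is convex.

Let $G\ge0$ be the function, radial about $x_0$ and supported in $\overline B$, which solves $-\Delta G=\delta_{x_0}-|B|^{-1}\chi_B$. Then $\int|\nabla G|\le Cs$. The matrix $\mathsf A:=\sqrt{\det g}\,g^{-1}$ satisfies $|\mathsf A-I|\le C\eta$. Approximating $G$ in $W^{1,1}$ by nonnegative test functions gives $\int\mathsf A\nabla f\cdot\nabla G\le0$. Hence
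\[
f(x_0)-\langle f\rangle=\int\nabla f\cdot\nabla G\le\int(I-\mathsf A)\nabla f\cdot\nabla G\le C\eta s\le C\eps .
\]
Since $d_T(w,q)$ is subharmonic, \eqref{splitting} now gives $F(x_0)\le\langle F\rangle+C\eps$. On the other hand, by the choice of $x_0$,
\[
F(x_0)-\langle F\rangle\ge\frac\mu2\big(\langle|x|^2\rangle-|x_0|^2\big)=c\mu s^2 .
\]
Thus $\mu^7\le C\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: perturbed}]
Apply Lemma \ref{lem: approximation} with $\lambda=DH(1)^{1/2}$, and set
\[
b(r):=\lambda^{-1}H(r)^{1/2},\qquad b_x(r):=H(w,x,r)^{1/2}.
\]
The Riemannian and Euclidean measures differ by a factor $1+O(\eta)$. Using also ($h2$), we have
\begin{equation}\label{comparison}
|b(r)-b_0(r)|\le C\eta^{1/14},\qquad b(r)\ge(r/D)^{3/2}\qquad\text{for }\eta\le r\le1/2 .
\end{equation}
In particular $w$ is not constant, if $\eta_0$ is small. Let $\rho:=\eta^{1/28}$.

\smallskip
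\textbf{Step 1)} \emph{The map $w$ has a point of order at least $3/2$ in $B_\rho$.}
Otherwise all the points of $B_\rho$ have order $1$, by Lemma \ref{lem: gap}. Then $|\nabla w|=|\omega|$ in $B_\rho$, where $\omega$ is single-valued and has harmonic components. Expanding these in homogeneous harmonic polynomials, we get
\[
W(r):=\frac1{r^{m}}\int_{B_r}|\nabla w|^2=\sum_{j\ge0}c_jr^{2j}\quad\text{for }r\le\rho,\qquad c_j\ge0 .
\]
Consequently, for any $\theta\in(0,1/2)$,
\begin{equation}\label{three scales}
W(\theta\rho)\le c_0+\theta^2W(\rho)\le W(\theta^2\rho)+\theta^2W(\rho).
\end{equation}

Let $Z(r):=b_0(r)^2/r^2$. By \eqref{E and H}, $Z(r)\le W(r)\le C(m)Z(2r)$. Note that $\rho^{3/2}=\eta^{3/56}$, while $\eta^{1/14}=\eta^{4/56}$. So, if $\eta_0$ is small in terms of $m$, $\theta$ and $D$, then \eqref{comparison} gives $1/2\le b_0/b\le2$ on $[\theta^2\rho,2\rho]\subset[\eta,1/2]$. Now ($h2$) implies
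\[
Z(2\theta^2\rho)\le16D(2\theta)^{2\delta}Z(\theta\rho),\qquad Z(2\rho)\le32D\,\theta^{-1}Z(\theta\rho).
\]
Inserting these bounds in \eqref{three scales}, we obtain
\[
0<Z(\theta\rho)\le C(m)D\,(\theta^{2\delta}+\theta)\,Z(\theta\rho).
\]
This is false if $\theta=\theta(m,\delta,D)$ has been chosen small enough.

\smallskip
\textbf{Step 2)} \emph{Conclusion.}
Let $y\in B_\rho$ have order at least $3/2$. By Theorem \ref{thm: GS}(3), $b_y(1/4)\ge2^{3/2}b_y(1/8)$. Since $|\nabla w|\le C$ in $B_{1/2}$, we have $|b_y(r)-b_0(r)|\le C\rho$ for $r\le1/4$. Together with \eqref{comparison}, this gives
\[
b(1/4)\ge2^{3/2}b(1/8)-C\eta^{1/28}.
\]
As $b(1/8)\ge(8D)^{-3/2}$, the theorem follows by squaring.
\end{proof}

\section{The interior Lipschitz bound}\label{sec: lipschitz}

We return to the sequence of Proposition \ref{prop: summary}, and denote by $H_n$, $E_n$, $N_n$, $Q_n$ the quantities associated with $v_n$. Define
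\[
J_n(r):=\frac{H_n(r)}{\lambda_n^2r^3}.
\]
Since $H_n(r)\le C\lambda_n^2r^2\sup_{B_r}e_n$, we have
\begin{equation}\label{macro}
J_n(\tau R_n)\to0\qquad\text{for every fixed }\tau\in(0,1).
\end{equation}
In the other direction, \eqref{caccioppoli} gives
\begin{equation}\label{linear}
H_n(r)\ge c\lambda_n^2r^2\qquad\text{for }0<r<R_n .
\end{equation}
Thus $J_n$ is bounded below at each fixed radius. We shall carry this lower bound up to the radius $\tau R_n$, and so contradict \eqref{macro}. The first point is that the growth of $v_n$ is strictly superlinear.

\begin{lemma}\label{lem: superlinear}
There are $r_0>0$, $\delta\in(0,1/4)$ and $\tau_0\in(0,1)$ such that, for large $n$,
\[
N_n(r)\ge1+\delta\qquad\text{for }r\in[r_0,\tau_0R_n].
\]
\end{lemma}

\begin{proof}
The function $e$ is nonnegative and nonconstant, so it is not harmonic. Since it is subharmonic, $W(r):=r^{-m}\int_{B_r}e$ is nondecreasing and nonconstant. Fix $r_0$ such that
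\begin{equation}\label{strict}
\frac1{r_0}\int_0^{r_0}W(r)\,dr<W(r_0).
\end{equation}
Note that $E_n(r)/(\lambda_n^2r^2)\to W(r)$ uniformly on $(0,r_0]$.

For every unit vector $\zeta$,
\[
d_X^2\big(v_n(r_0\zeta),v_n(0)\big)\le r_0\int_0^{r_0}|\partial_rv_n|^2(r\zeta)\,dr .
\]
We integrate in $\zeta$, use the second identity in \eqref{identities}, and integrate by parts:
\[
H_n(r_0)\le(1+o(1))\,r_0\int_0^{r_0}\frac{Q_n(r)}{r^2}\,dr
=\frac{E_n(r_0)}2+\frac{r_0}2\int_0^{r_0}\frac{E_n(r)}{r^2}\,dr+o(\lambda_n^2).
\]
By \eqref{strict}, $\limsup_nH_n(r_0)/E_n(r_0)<1$. Hence $N_n(r_0)\ge1+2\delta$ for some $\delta\in(0,1/4)$ and all large $n$. The monotonicity of $e^{C_0r/R_n}N_n(r)$ gives the result, with $\tau_0$ depending on $\delta$ and $m$.
\end{proof}

Let $\tau\in(0,\tau_0]$, to be fixed below. Following \cite{SZ}, we introduce the threshold
\[
\bar r_n:=\sup\Big\{r\in[r_0,\tau R_n]:\ e^{C_0r/R_n}N_n(r)<\frac32\Big\},
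\]
with $\bar r_n:=r_0$ if the set is empty. Beyond $\bar r_n$, the Almgren formula is sufficient.

\begin{lemma}\label{lem: above}
There is $c>0$ such that $J_n(\tau R_n)\ge cJ_n(\bar r_n)$ for large $n$.
\end{lemma}

\begin{proof}
On $(\bar r_n,\tau R_n]$ we have $N_n(r)\ge\frac32(1-C_0r/R_n)$. By \eqref{log H}, $(\log J_n)'\ge-4C_0/R_n$ there, and it suffices to integrate.
\end{proof}

Before $\bar r_n$, that formula would allow $J_n$ to decay, and we use Theorem \ref{thm: perturbed} instead.

\begin{lemma}\label{lem: below}
If $\tau$ is small enough, there is $c>0$ such that $J_n(\bar r_n)\ge c$ for large $n$.
\end{lemma}

\begin{proof}
On $[r_0,\bar r_n)$ we have $1+\delta\le N_n\le3/2$. Integrating \eqref{log H}, we find $D=D(m)$ such that
\begin{equation}\label{doubling}
\frac1D\Big(\frac{r'}r\Big)^{2+2\delta}\le\frac{H_n(r')}{H_n(r)}\le D\Big(\frac{r'}r\Big)^3\qquad\text{for }r_0\le r\le r'\le\bar r_n .
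\end{equation}
By \eqref{caccioppoli} and \eqref{doubling}, after enlarging $D$ we also have
\[
r\sup_{B_r}|dv_n|\le DH_n(r)^{1/2}\qquad\text{for }r_0\le r\le\bar r_n/4 .
\]
Let $\eta_0$ and $C_*$ be given by Theorem \ref{thm: perturbed} for these $\delta$ and $D$. By \eqref{linear} and the lower bound on $\lambda_n$, there is $C_1\ge r_0$ such that $H_n(r)^{1/2}\ge r/C_1$. None of these constants depends on $\tau$. Put
\[
\eta_n(r):=\frac{C_1}r+\frac r{R_n}.
\]
Suppose that $r_0\le r\le\bar r_n/4$ and $\eta_n(r)\le\eta_0$. After rescaling $B_r$ to $B_1$, the map $v_n$ satisfies all the assumptions of Theorem \ref{thm: perturbed} with $\eta=\eta_n(r)$; for ($h2$), note that $r\eta_n(r)\ge r_0$. Therefore
\begin{equation}\label{step}
J_n(r/4)\ge\big(1-C_*\eta_n(r)^{1/28}\big)J_n(r/8).
\end{equation}

Let $s_0\ge8r_0$ and $s_j:=2^js_0$. Summing two geometric series, we get
\[
\sum_{j:\ s_j\le\tau R_n}\eta_n(s_j)^{1/28}\le C\big((C_1/s_0)^{1/28}+\tau^{1/28}\big).
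\]
Fix $s_0$ large and $\tau$ small, independently of $n$, so that the right-hand side is at most $\min\{\eta_0^{1/28},1/(2C_*)\}$.

If $\bar r_n<4s_0$, the assertion follows from \eqref{linear}. Otherwise let $k$ be the largest index with $s_k\le\bar r_n/4$. We apply \eqref{step} with $r=s_0,\dots,s_k$, and use $\prod(1-t_j)\ge1-\sum t_j$. This gives
\[
J_n(s_k/4)\ge\tfrac12J_n(s_0/8)\ge c,
\]
where the last inequality is again \eqref{linear}. Since $\bar r_n/32\le s_k/4\le\bar r_n$, the first inequality in \eqref{caccioppoli} completes the proof.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm: main}]
By Lemmas \ref{lem: above} and \ref{lem: below}, there is a fixed $\tau>0$ for which $\liminf_nJ_n(\tau R_n)>0$. This contradicts \eqref{macro}.
\end{proof}

\section{Concentration of curvature and optimality}\label{sec: curvature}

\begin{proof}[Proof of Theorem \ref{thm: curvature}]
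Let $K'$ be a compact neighbourhood of $K$. By \eqref{gradient} and Theorem \ref{thm: main},
\begin{equation}\label{on K'}
|du|^2+|du|\,|\nabla du|\le C_2\En\qquad\text{on }K'.
\end{equation}
Fix $x\in K$ and put
\[
\mu:=|du|(x),\qquad r:=\frac{c_2\mu^2}{\En},\qquad \lambda:=r\mu=\frac{c_2\mu^3}{\En},
\]
where $c_2>0$ is small and independent of $u$ and $x$. Let $\sigma$ and $\lambda_*$ be as in Lemma \ref{lem: decay}.

\smallskip
\textbf{Case 1)} \emph{$\lambda\ge\lambda_*$.}
Since $r\le c_2C_2$, the ball of radius $r$ about $x$ lies in $K'$, and $g$ is $\sigma$-flat on it. On this ball \eqref{on K'} gives $|du|\ge\mu/2$, and then
\[
r^2|\nabla du|\le\frac{2C_2\En r^2}{\mu}=2C_2c_2\lambda\le\sigma\lambda .
\]
After rescaling, Lemma \ref{lem: decay} yields $|\Lambda^2du|(x)\le Cr^{-2}e^{-c\lambda}$. In this case $\mu\ge c\En^{1/3}$. Hence $r^{-2}\le C\En^{2/3}$ and $|\nabla du|(x)\le C_2\En/\mu\le C\En^{2/3}$.

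\smallskip
\textbf{Case 2)} \emph{$\lambda<\lambda_*$.}
Now $|\Lambda^2du|(x)\le\mu^2\le C\En^{2/3}$, and the exponential factor in the statement is bounded below. By \eqref{on K'}, $|du|^2\le C\En^{2/3}$ on the ball of radius $c_2\En^{-1/3}$ about $x$. We rescale this ball to $B_1$, and Lemma \ref{lem: small} gives $|\nabla du|(x)\le C\En^{2/3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: compact}]
The convergence follows from \eqref{on K'} and the Arzel\`a--Ascoli theorem. Let $q(x)\ne0$. For large $n$ we are in Case 1 above, with $r$ bounded away from $0$ and $\lambda$ comparable to $\En(u_n)^{1/2}$. Let $t_n$ be the functions given by Lemma \ref{lem: decay}, read in the original coordinates. Near $x$, a subsequence of $t_n/\En(u_n)^{1/2}$ converges in $C^2$ to a harmonic function $f$, and $q=df\otimes df$.
\end{proof}

Finally we justify Remark 1). Let $\Sigma$ be a closed hyperbolic surface, and let $\phi$ be a holomorphic quadratic differential on $\Sigma$ with simple zeros. By \cite{Wo}, for each $s>0$ there is a harmonic diffeomorphism $u_s$ from $\Sigma$ onto a hyperbolic surface, with Hopf differential $s\phi$. Its lift is an equivariant map into $\mathbb H^2\subset\mathbb H^3$, and so defines a solution of \eqref{flat}. If $\mu_1\ge\mu_2$ are the singular values of $du_s$, then $\mu_1^2-\mu_2^2=4s|\phi|$. Together with the Gauss--Bonnet theorem, this gives
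\[
0\le|du_s|^2-4s|\phi|=2\mu_2^2\le2|\Lambda^2du_s|,\qquad \int_\Sigma|\Lambda^2du_s|=\mathrm{Area}(\Sigma).
\]
Thus the energy is comparable to $s$ for large $s$, and $|du_s|^2/s\to4|\phi|$ in $L^1$. Near a zero, $|\phi|$ is comparable to $|z|$. Therefore the gradients of $|du_s|^2/s$ are not equicontinuous, and $|du_s|/\sqrt s$ is unbounded in $C^{0,\alpha}$ for every $\alpha>1/2$.

Moreover, Theorem \ref{thm: gauge} gives $|\Lambda^2du_s|\le Cs^{2/3}\exp(-cs^{1/2}|\phi|^{3/2})$. So, for a large fixed $R$ and all large $s$, at least half of the integral of $|\Lambda^2du_s|$ comes from the discs of radius $Rs^{-1/3}$ about the zeros of $\phi$. It follows that $\sup|\Lambda^2du_s|\ge cs^{2/3}$, that is, $\sup|F_A|\ge cL^{4/3}$. Products of $\Sigma$ with a flat torus give the same conclusions in every dimension.

\begin{thebibliography}{99}

\bibitem{AS} S.~N. Armstrong and C.~K. Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 49:423--481, 2016.

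\bibitem{CDP} M.~Coornaert, T.~Delzant, and A.~Papadopoulos. \emph{G\'eom\'etrie et th\'eorie des groupes}. Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{Co} K.~Corlette. Flat $G$-bundles with canonical metrics. \emph{J. Differential Geom.}, 28:361--382, 1988.

\bibitem{DDW} G.~Daskalopoulos, S.~Dostoglou, and R.~Wentworth. Character varieties and harmonic maps to $\R$-trees. \emph{Math. Res. Lett.}, 5:523--533, 1998.

\bibitem{Do} S.~K. Donaldson. Twisted harmonic maps and the self-duality equations. \emph{Proc. London Math. Soc.}, 55:127--131, 1987.

\bibitem{ES} J.~Eells and J.~H. Sampson. Harmonic mappings of Riemannian manifolds. \emph{Amer. J. Math.}, 86:109--160, 1964.

\bibitem{Gr} M.~Gromov. Hyperbolic groups. In \emph{Essays in group theory}, pages 75--263. Springer, 1987.

\bibitem{GS} M.~Gromov and R.~Schoen. Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one. \emph{Publ. Math. IH\'ES}, 76:165--246, 1992.

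\bibitem{HW} A.~Haydys and T.~Walpuski. A compactness theorem for the Seiberg--Witten equation with multiple spinors in dimension three. \emph{Geom. Funct. Anal.}, 25:1799--1821, 2015.

\bibitem{HWZ} S.~He, R.~Wentworth, and B.~Zhang. $\mathbb Z/2$ harmonic $1$-forms, $\R$-trees, and the Morgan--Shalen compactification. Preprint, 2024.

\bibitem{KS} N.~Korevaar and R.~Schoen. Sobolev spaces and harmonic maps for metric space targets. \emph{Comm. Anal. Geom.}, 1:561--659, 1993.

\bibitem{MSWW} R.~Mazzeo, J.~Swoboda, H.~Weiss, and F.~Witt. Ends of the moduli space of Higgs bundles. \emph{Duke Math. J.}, 165:2227--2271, 2016.

\bibitem{Mi} Y.~Minsky. Harmonic maps into hyperbolic $3$-manifolds. \emph{Trans. Amer. Math. Soc.}, 332:607--632, 1992.

\bibitem{Mo} T.~Mochizuki. Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces. \emph{J. Topol.}, 9:1021--1073, 2016.

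\bibitem{NTTV} B.~Noris, H.~Tavares, S.~Terracini, and G.~Verzini. Uniform H\"older bounds for nonlinear Schr\"odinger systems with strong competition. \emph{Comm. Pure Appl. Math.}, 63:267--302, 2010.

\bibitem{Pa} G.~J. Parker. Concentrating Dirac operators and generalized Seiberg--Witten equations. Preprint, 2023.

\bibitem{ST} N.~Soave and S.~Terracini. Liouville theorems and $1$-dimensional symmetry for solutions of an elliptic system modelling phase separation. \emph{Adv. Math.}, 279:29--66, 2015.

\bibitem{SZ} N.~Soave and A.~Zilio. Uniform bounds for strongly competing systems: the optimal Lipschitz case. \emph{Arch. Ration. Mech. Anal.}, 218:647--697, 2015.

\bibitem{Sun} X.~Sun. Regularity of harmonic maps to trees. \emph{Amer. J. Math.}, 125:737--771, 2003.

\bibitem{Ta1} C.~H. Taubes. $\mathrm{PSL}(2;\mathbb C)$ connections on $3$-manifolds with $L^2$ bounds on curvature. \emph{Camb. J. Math.}, 1:239--397, 2013. Corrigendum, 3:619--631, 2015.

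\bibitem{Ta2} C.~H. Taubes. Compactness theorems for $\mathrm{SL}(2;\mathbb C)$ generalizations of the $4$-dimensional anti-self dual equations. Preprint, 2013.

\bibitem{WZ} T.~Walpuski and B.~Zhang. On the compactness problem for a family of generalized Seiberg--Witten equations in dimension $3$. \emph{Duke Math. J.}, 170:3891--3934, 2021.

\bibitem{Wo} M.~Wolf. The Teichm\"uller theory of harmonic maps. \emph{J. Differential Geom.}, 29:449--479, 1989.

\end{thebibliography}

\end{document}
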